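\documentclass[12pt,a4paper,leqno,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\1}{\mathbf 1}
\newcommand{\zf}{\zeta_\flat}

\title{Sharp tails throughout the absorbing phase of Stochastic Sandpiles and Activated Random Walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Stochastic Sandpile Model with any threshold, and Activated Random Walks with any sleep rate, started from a Poisson configuration on $\Z^d$. At every subcritical density we determine the tail of the number of jumps out of the origin. Minus the logarithm of the probability of $l$ jumps is of order $\sqrt l$ for $d=1$, is asymptotic to $\pi l/\log l$ for $d=2$, and is asymptotic to $\gamma_d l$ for $d\ge3$, where $e^{-\gamma_d}$ is the return probability of simple random walk. For Activated Random Walks we also prove that the last time of activity at the origin has a stretched exponential tail at every subcritical density. For that model this answers a question of Sidoravicius and Teixeira.
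\end{abstract}

\maketitle

\section{Introduction}

The Stochastic Sandpile Model (SSM) and Activated Random Walks (ARW) are conservative particle systems on $\Z^d$, proposed as models of self-organized criticality. In the SSM one fixes an integer $\kappa\ge2$. A site with at least $\kappa$ particles topples at rate one, sending $\kappa$ of them to independent uniform neighbors. In the ARW, active particles perform simple random walks at rate one. A particle that is alone falls asleep at rate $\lambda\in(0,\infty)$, and the next arrival wakes it up.

We start both models from independent Poisson$(\zeta)$ numbers of particles, all of them active in the ARW. There is a critical density $\zeta_c$, below which every site eventually comes to rest and above which activity never ends. We ask how much activity a site sees when $\zeta<\zeta_c$.

\medskip
{\bf Earlier work -} Rolla and Sidoravicius \cite{RS} proved that $\zeta_c>0$ for $d=1$. Sidoravicius and Teixeira \cite{ST} proved it for both models in all dimensions. Their main theorem says that, for \emph{small} $\zeta$, the state of the origin changes more than $l$ times with probability at most $C\exp\{-c\log^2l\}$. They also defined $\zeta_*$ as the supremum of the densities at which the last time $\tau$ of activity at the origin has finite mean, and asked whether $\zeta_*=\zeta_c$.

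Since then, bounds on $\zeta_c$ have been obtained in \cite{StT,PR,CFT}, among other works. For the ARW, $\zeta_c$ is known not to depend on the ergodic initial law \cite{RSZ}, and on $\Z$ it equals the stationary density of the driven system \cite{HJJ,F}. The result closest to ours is due to Johnson and Richey \cite{JR}. For the ARW on $\Z$ with Bernoulli initial data, they show that the odometer has tail $\exp\{-\Theta(\sqrt l)\}$ at every $\zeta<\zeta_c$. For $d\ge2$, and for the SSM in any dimension, we know of no published improvement of the tail bound of \cite{ST}.

\medskip
{\bf Main results -} Let $u(0)$ be the total number of jumps out of the origin. We show that
\begin{equation}
\begin{array}{c}
\text{for both models, every $d\ge2$ and every $\zeta\in(0,\zeta_c)$, the leading term of}\\
\text{$\log\PP_\zeta[u(0)\ge l]$ is explicit and depends only on the dimension,}
\end{array}
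\end{equation}
see Theorem~\ref{t:main}, which also gives the correct order for $d=1$. The universality has a simple cause. An optimal way to produce many jumps is to fill a box, and then to let one extra particle return to the origin many times.

Our second result is that
\begin{equation}
\text{for the ARW, $\zeta_*=\zeta_c$ in every dimension,}
\end{equation}
see Theorem~\ref{t:time}. We do not prove this for the SSM, see Remark~\ref{r:ssm}. Nor do we identify the constant in front of $\sqrt l$ for $d=1$.

\medskip
{\bf Replacement and pinning -} We first prove a finite-size criterion. If a box is likely to stabilize with few jumps, then the boxes of a tiling can be replaced, one at a time, by regions that merely contain traps and a few sources. This extends to blocks the single-site weak stabilization of Stauffer and Taggi \cite{StT}. The resulting system is a parking process, see \cite{DLS,BP} for the subcritical theory of such processes. We analyze it by a Peierls argument, as in \cite{DLS}, combined with an exponential martingale. The use of forced moves and of sprinkling comes from \cite{RS,ST}.

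For the ARW the criterion follows quickly from fixation. For the SSM it does not, because forced moves leave sites in the middle of a toppling, a state less favorable than the initial one. There we view the odometer as an interface. Above the threshold of the criterion, boxes able to pin this interface must be rare, and then a droplet of activity grows. The pinning construction is inspired by Dirr, Dondl and Scheutzow \cite{DDS}; see also \cite{BT} for finite-size criteria for interfaces.

\medskip
{\bf Organization -} Section~\ref{s:not} contains the notation and the main statements. The criterion is proved in Section~\ref{s:crit}, and Theorems~\ref{t:main} and~\ref{t:time} in Sections~\ref{s:abs} and~\ref{s:time}. The auxiliary lemmas are proved in Sections~\ref{s:trap} and~\ref{s:aux}.

\section{Notation}\label{s:not}

We write $|x|$ for the supremum norm, $|x|_2$ for the Euclidean norm, and $B_L=[-L,L]^d\cap\Z^d$. A set $V$ has outer boundary $\partial V$, inner boundary $\partial_iV$ and closure $\bar V=V\cup\partial V$. For a function $f$ we put $f(V)=\sum_{x\in V}f(x)$.

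Let $X$ be a discrete time simple random walk, with law $P_x$ and transition operator $P$, and put $\Delta=P-I$. The exit time from $V$ is $T_V$, the Green function is $G_V$, and $G_Vf(x)=\sum_yG_V(x,y)f(y)$. For $d\ge3$ we set $G=G_{\Z^d}$ and
\[
\gamma_d=-\log P_0[X\text{ returns to }0]=-\log\big(1-1/G(0,0)\big).
\]
We use the local central limit theorem, Gaussian upper bounds, the bound $G(0,x)\le C|x|^{2-d}$, and the fact that $G_{B_r}(0,0)$ equals $r+1$, $\frac2\pi\log r+O(1)$ and $G(0,0)-O(r^{2-d})$ for $d=1$, $d=2$ and $d\ge3$ respectively. See \cite{LL}.

Below, $u_V$ is the number of jumps made from each site when $V$ is stabilized with killing outside $V$, and $u=\lim_nu_{B_n}$. It is standard that $u(0)$ has the law of the total number of jumps out of the origin in the continuous time process, see \cite{RS,R}. Thus $\zeta_c=\sup\{\zeta:u(0)<\infty\text{ a.s.}\}$.

\begin{theorem}\label{t:main}
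Consider the SSM with $\kappa\ge2$ or the ARW with $\lambda\in(0,\infty)$, and let $0<\zeta<\zeta_c$. As $l\to\infty$,
\begin{equation}\label{e:main}
-\log\PP_\zeta[u(0)\ge l]=
\begin{cases}
\Theta(\sqrt l), & d=1,\\[1mm]
\dfrac{\pi l}{\log l-2\log\log l}+O\Big(\dfrac l{\log^2l}\Big), & d=2,\\[3mm]
\gamma_dl+O\big(l^{d/(2d-2)}\big), & d\ge3.
\end{cases}
\end{equation}
\end{theorem}

The number of changes of state at the origin, which is the quantity bounded in \cite[Theorem~2.1]{ST}, lies between $c\,u(0)$ and $3u(0)+C$. So \eqref{e:main} gives the exact order of its logarithmic tail too.

\begin{theorem}\label{t:time}
Consider the ARW with $d\ge1$ and $\zeta<\zeta_c$, and let $\tau$ be the last time at which the state of the origin changes. There are $c,C>0$ such that, for all $n,t\ge1$,
\[
\PP_\zeta[u_{B_n}(0)\ne u(0)]\le C\exp\{-n^c\}\qquad\text{and}\qquad\PP_\zeta[\tau>t]\le C\exp\{-t^c\}.
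\]
\end{theorem}

Constants $c,C>0$ may depend on the model and on the parameters fixed in the argument at hand, but not on the scale. All densities under consideration are bounded by one fixed constant. An event holds \emph{with overwhelming probability} (w.o.p.) at scale $L$ if its probability is at least $1-C\exp\{-L^c\}$.

\subsection{Diaconis-Fulton representation}

Each site has a stack of i.i.d.\ instructions pointing to a uniform neighbor. For $v:\Z^d\to\{0,1,\dots\}$, let $\D v(x)$ be the number of arrivals at $x$ minus the number of departures from $x$, when each site $y$ executes its first $v(y)$ instructions. Each site also has integer \emph{capacities} $K_x(k)$, $k\ge0$. Given a configuration $\xi:\Z^d\to\Z$, we say that $v$ is \emph{stable at} $x$ if
\[
\xi(x)+\D v(x)\le K_x(v(x)).
\]
A jump from $x$ is \emph{legal} when this inequality fails. Both models are of this form, with capacities in $[0,K]$.
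\begin{itemize}
\item For the ARW, $K=1$ and the $K_x(k)$ are i.i.d.\ Bernoulli with parameter $p=\lambda/(1+\lambda)$. Here $K_x(k)=1$ means that a sleep instruction lies between the $k$-th and $(k+1)$-th jump instructions.
\item For the SSM, $K=\kappa-1$ and $K_x(k)=K\,\1\{\phi(x)+k\equiv0 \bmod\kappa\}$. The true model has \emph{phases} $\phi\equiv0$, and a toppling is a sequence of $\kappa$ legal jumps. Other phases will appear in the proofs.
\end{itemize}
For the ARW, all references to phases should be ignored. The basic observation is that
\begin{equation}\label{e:mono}
\begin{array}{c}
\text{if $v$ is stable at $x$, $v'(x)=v(x)$ and $v'\le v$ at the neighbors of $x$,}\\
\text{then $v'$ is stable at $x$.}
\end{array}
\end{equation}
So legal jumps never overtake a stable function. For finite $V$, legal jumps in $V$, made in any order, therefore end at the least function $u_V$ that is stable on $V$. It increases with $V$ and $\xi$, and decreases with the capacities. If $u$ is finite, it is stable everywhere.

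We also make \emph{forced} jumps, which need not be legal and may create negative contents. If their odometer is $W$, the \emph{shifted system} has configuration $\xi+\D W$, and its instructions and capacities are shifted by $W$. Let $u_V^W$ be its odometer in $V$. By minimality,
\begin{gather}
W+u^W_V\text{ is stable on $V$, so that }u_V\le W+u_V^W,\label{e:up}\\
\text{if $v$ is stable on $V$ and $v\ge W$ on $\bar V$, then $v\ge W+u_V^W$ on $\bar V$.}\label{e:down}
\end{gather}
Together with \eqref{e:mono}, this implies that for $V'\subset V$,
\begin{equation}\label{e:restr}
\text{$u_V|_{V'}$ is the odometer in $V'$ of $\xi$ plus the particles received from $V\setminus V'$.}
\end{equation}
We never look at unread instructions when choosing jumps, so the shifted instructions are again i.i.d. If we have not looked at the capacities of a site, then the shifted ones are again i.i.d.\ Bernoulli for the ARW, and have phase $\phi+W$ for the SSM.

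\section{A finite-size criterion}\label{s:crit}

We start with two lemmas, proved in Sections~\ref{s:aux} and~\ref{s:trap} respectively. The first compares odometers with potentials.

\begin{lemma}\label{l:pot}
Let $B$ be a translate of $B_L$, let $\xi$ be Poisson$(\zeta)$, and let the phases be any function of $\xi$. Let $W\le CL^2$ be deterministic and supported on $\partial B$. Put $v=W+u_B^W$, and let $\sigma=\xi+\D v\in[0,K]$ be the final configuration in $B$. The following hold w.o.p.
\begin{enumerate}
\item[(a)] $|v(x)-E_xW(X_{T_B})-G_B(\zeta-\sigma)(x)|\le L^{7/4}$ for all $x\in B$.
\item[(b)] If $W=0$, then $|v(x)-v(y)|\le CL|x-y|+2L^{7/4}$ for all $x,y\in B$.
\item[(c)] Fix $\beta\in(0,1)$. If $W=0$ and $\max v\le\beta^2L^2$, then $v\le C_0\beta L$ on $\partial_iB$. Here $C_0$ does not depend on $\beta$.
\end{enumerate}
\end{lemma}

The second concerns the system with all capacities zero and configuration $s^+-s^-$. We think of $s^+$ as \emph{sources} and of $s^-$ as \emph{traps}, each trap absorbing one particle.

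\begin{lemma}[Trapping Lemma]\label{l:trap}
There is $c_1=c_1(d)>0$ with the following property. Tile $\Z^d$ by translates of a cube, called blocks, and let $(s^+,s^-)$ be i.i.d.\ over the blocks. Suppose that $s^-\in\{0,1\}$ and that $0\le s^+\le\xi+C$ for a homogeneous Poisson field $\xi$. Suppose also that, for some $\delta\in(0,1)$, the mean density of $s^-$ is at least $\delta$ and that of $s^+$ is at most $c_1\delta^{2d+1}$. Then the odometer $\hat u_V(x)$ of this system satisfies the upper bounds on the tail in \eqref{e:main}, uniformly in $V$ and $x$.
\end{lemma}

\begin{definition}
For $\xi$ Poisson$(\zeta)$, let
\[
f_L(\zeta,\beta)=\EE\Big[\max_\phi\PP\big[\max\nolimits_x u_{B_L}(x)>\beta^2L^2\,\big|\,\xi\big]\Big].
\]
The density $\zeta$ is \emph{flat} if $f_L(\zeta,\beta)\to0$ as $L\to\infty$, for every $\beta>0$. Let $\zf$ be the supremum of the flat densities.
\end{definition}

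Zero is flat. By monotonicity, so is every density below $\zf$.

\begin{theorem}\label{t:crit}
There is $C_1$ with the following property. Suppose that $\beta\in(0,1)$ and $\liminf_Lf_L(\zeta,\beta)<\beta$, and let
\[
0\le\rho\le\zeta-C_1\beta^{1/(4d+2)}.
\]
Then at density $\rho$ the upper bounds on the tail in \eqref{e:main} hold for $u_V(x)$, uniformly in $V$, in $x$, and in the phases, which may depend on $\xi$. In particular $\rho$ is flat.
\end{theorem}

\begin{proof}
Take a large $L\ge1/\beta$ with $f_L(\zeta,\beta)<\beta$, and put $H=\beta^2L^2$ and $b=\lceil C_0\beta L\rceil$. The blocks are translates of $B_{L+1}$. A block $\hat B$ consists of an interior $B$, which is a translate of $B_L$, and a \emph{wall} $\hat B\setminus B$. We may assume that $V$ is a union of blocks. Let $\xi$ be the initial configuration, let $\xi'$ be an independent Poisson$(\zeta-\rho)$ field, and put $\eta=\xi+\xi'$.

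A \emph{trial} in $B$ is the stabilization of $\eta$ in $B$. It is stopped, and \emph{fails}, as soon as some site has made more than $H$ jumps or some site of $\partial_iB$ has made more than $b$ jumps. During a trial we give priority to any site whose content exceeds $\max(\eta,K)$. The total excess over this level is then never more than one, so no content in $B$ increases by more than $K+1$. Let $q_B$ be the maximum over the phases of the probability of failure given $\eta$. By Lemma~\ref{l:pot}(c), $\EE q_B\le2\beta$.

Condition on $\xi$, $\xi'$ and $\phi$. Consider a system in which a block $\hat B$ has its true capacities, while some other blocks may have been modified already. Condition also on the capacities outside $\hat B$. Let $v$ be the odometer of this system in $V$. Let $v^{\rm g}\le v^{\rm b}$ be the odometers obtained when the capacities in $\hat B$ are replaced by the following values, which do not depend on $k$:
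\[
\begin{array}{lll}
\text{good block:} & \eta\text{ on }B, & -b\text{ on the wall},\\
\text{bad block:} & -(K+1)\text{ on }B, & -(b+1)\text{ on the wall}.
\end{array}
\]
We claim that
\begin{equation}\label{e:replace}
\begin{array}{c}
\text{$v$ is stochastically dominated by $(H+1)\1_B$ plus the mixture}\\
\text{of $v^{\rm g}$ and $v^{\rm b}$ with weights $1-q_B$ and $q_B$.}
\end{array}
\end{equation}

To see this, first perform the jumps of $v^{\rm g}$. This does not involve the true capacities in $\hat B$. It leaves a configuration $\eta^{\rm g}$ which is at most $\eta$ on $B$ and at most $-b$ on the wall. Next perform the jumps that a trial would make from the configuration $\eta$, using the shifted instructions and the shifted true capacities. Given the first stage, this trial fails with probability at most $q_B$.

If it succeeds, the total odometer is stable on $V$. Indeed the actual contents in $B$ are at most those of the trial, each site of the wall has received at most $b$ particles, and nothing has changed outside $\hat B$. So $v\le v^{\rm g}+H\1_B$.

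If it fails, the contents are at most $\eta^{\rm g}+K+1$ on $B$ and at most $\eta^{\rm g}+b+1$ on the wall. We then finish the stabilization with zero capacities in $\hat B$, which produces a function that is stable for the true capacities. On the other hand, $v^{\rm b}-v^{\rm g}$ is obtained by stabilizing $\eta^{\rm g}$ with the bad capacities. In this second problem the excess of content over capacity is at least as large at every site of $\hat B$. The two problems agree outside $\hat B$, and both use fresh instructions. So, given the past, the last stage is dominated by the conditional law of $v^{\rm b}-v^{\rm g}$ given the first stage. Since $v^{\rm g}\le v^{\rm b}$, this proves \eqref{e:replace}.

Apply \eqref{e:replace} to each block in turn, so that blocks are declared bad independently with probabilities $q_B$. Subtracting the new capacities from $\xi$, and discarding some traps, we find that $u_V$ is dominated by $H+1+\hat u_V$, where
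\[
\begin{array}{lll}
s^+=\xi+b+1, & s^-=0 & \text{on the walls},\\
s^+=\xi+K+1, & s^-=0 & \text{in the interior of bad blocks},\\
s^+=0, & s^-=\1\{\xi'\ge1\} & \text{in the interior of good blocks}.
\end{array}
\]
These fields are i.i.d.\ over the blocks, and their law does not involve the phases. The walls occupy a fraction at most $C/L\le C\beta$ of the sites. By the Cauchy-Schwarz inequality, the density of $s^+$ is at most $C\sqrt\beta$. The density of $s^-$ is at least $c(\zeta-\rho)-C\beta$. These constants do not depend on $\beta$ or $L$, so Lemma~\ref{l:trap} applies if $C_1$ is large. The additive constant $H+1$ is absorbed by the error terms in \eqref{e:main}. Flatness follows from a union bound over the sites.
\end{proof}

\section{The absorption phase}\label{s:abs}

This section shows that the criterion holds at all subcritical densities.

\begin{proposition}\label{p:flat}
For both models, $\zeta_c\le\zf$.
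\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t:main}]
If $\zeta<\zeta_c$, there is a flat density above $\zeta$. Theorem~\ref{t:crit} with a small $\beta$ then gives the upper bounds on the tail.

For the lower bounds, let
\begin{equation}\label{e:r}
r=\lceil\sqrt l\,\rceil\ \ (d=1),\qquad r=\lceil\sqrt l/\log l\rceil\ \ (d=2),\qquad r=\lceil l^{1/(2d-2)}\rceil\ \ (d\ge3).
\end{equation}
With probability at least $\exp\{-Cr^d\}$ we have $\xi\ge K+1$ on $B_r$. On this event, one particle can be moved legally from the origin until it leaves $B_r$. Hence
\[
\PP_\zeta[u(0)\ge l]\ge\exp\{-Cr^d\}\big(1-1/G_{B_r}(0,0)\big)^l,
\]
and the asymptotics of $G_{B_r}(0,0)$ give the result.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:flat} for the ARW]
Let $\zeta<\zeta_c$. If $\max u_{B_L}>\beta^2L^2$, then by Lemma~\ref{l:pot}(b), w.o.p.\ we have $u\ge\beta^2L^2/2$ on at least $c(\beta)L^d$ sites of $B_L$. Since $u(0)<\infty$ a.s., Markov's inequality shows that the probability of this tends to zero. So $\zeta$ is flat.
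\end{proof}

For the SSM this argument only covers $\phi\equiv0$. In the rest of the section we consider the SSM, suppose that $\zf<\zeta_c$, and derive a contradiction. Fix $\delta\in(0,1)$ with $\zf+4\delta<\zeta_c$. We need the following lemma, proved in Section~\ref{s:aux}.

\begin{lemma}\label{l:move}
Let $B$ be a translate of $B_L$ and let $\xi$ be Poisson$(\zeta)$ on $B$. Let $w:\bar B\to[cL^2,CL^2]$ satisfy $\nu:=\zeta+\Delta w\ge0$ on $B$. Using extra randomness, one can make forced jumps from $\bar B$ whose odometer $W$ has the following properties.
\begin{enumerate}
\item[(a)] On $B$, $\xi+\D W$ is a Poisson field with intensity $\nu$.
\item[(b)] W.o.p., $|W-w|\le L^{7/4}$ on $\bar B$.
\item[(c)] Up to $o(1)$ in total variation as $L\to\infty$, the restriction of $W\bmod\kappa$ to $B$ is uniform and independent of $(\xi,\xi+\D W)|_B$.
\end{enumerate}
\end{lemma}

We first show that, above $\zf$, a box with random phases is unlikely to keep its odometer low.

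\begin{lemma}\label{l:rise}
There is $a\in(0,1/2)$ such that, at density $\zf+2\delta$ and with independent uniform phases,
\[
\PP\big[u_{B_\ell}\ge\delta\ell^2/10\text{ on }B_{a\ell}\big]\to1\qquad\text{as }\ell\to\infty.
\]
\end{lemma}

\begin{proof}
Take $a$ small, and suppose that the statement fails. By Lemma~\ref{l:pot}(b), there are $c_0>0$ and a sequence $\ell\to\infty$ along which
\begin{equation}\label{e:low}
\PP\big[u_{B_\ell}\le\delta\ell^2/8\text{ on }B_{a\ell}\big]\ge c_0.
\end{equation}
We will find a flat density above $\zf$. Fix a large integer $k$ and put
\[
M=k^{(4d+2)(d+3)},\quad g=c_2k^{-d-2},\quad \zeta'=\zf+g,\quad \rho=\max(\zf-g,0),
\]
where $c_2<\delta$ is small and does not depend on $k$. Let $L=M\ell$ and $V=B_L$. Consider a Poisson$(\zeta')$ configuration in $V$, with phases given by any function of it. We construct a small stable function by pasting local ones onto a global one.

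\emph{Local functions.} A \emph{candidate} is a cube $B=z+B_\ell$ with $z\in3\ell\Z^d$ and $\bar B\subset V$. Its \emph{core} is $z+B_{a\ell}$. In each candidate apply Lemma~\ref{l:move} with $w=\ell^2+\delta|x-z|_2^2$, so that $\nu=\zeta'+\delta\le\zf+2\delta$. The function $v_B=W+u_B^W$ is stable on $B$. Call the candidate \emph{successful} if
\begin{equation}\label{e:dip}
v_B\ge(1+\delta)\ell^2-\ell^{7/4}\text{ on }\partial B\qquad\text{and}\qquad v_B\le(1+\delta/4)\ell^2\text{ on the core}.
\end{equation}
The candidates have disjoint closures, and their number does not grow with $\ell$. By Lemma~\ref{l:move}(c), the shifted phases in all the candidates are, up to $o(1)$, uniform and independent of the shifted configurations. So by \eqref{e:low}, up to $o(1)$, the successes dominate independent events of probability $c_0$.

Call a set of candidates \emph{dense} if each cube $x+B_{k\ell}$, $x\in V$, contains one of them. Each such cube contains at least $ck^d$ candidates. Hence the set of successful candidates is dense, except with probability $CM^d\exp\{-ck^d\}+o(1)$.

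\emph{A global function.} Fix a deterministic dense set $\mathcal S$, and let $V'$ be $V$ with the cores of $\mathcal S$ removed. From any site of $V$, the walk leaves $V'$ within $(k\ell)^2+1$ steps with probability at least $c(a/k)^d$. So
\[
\chi(x):=(\zeta'-\rho)E_xT_{V'}\le Cgk^{d+2}\ell^2\le\delta\ell^2/4,
\]
by the choice of $c_2$. Apply Lemma~\ref{l:move} in $V$ with $w=(1+\delta/2)\ell^2+\chi$. Then $\nu=\rho$ on $V'$, and $\nu\ge0$ on the cores. Since $\rho$ is flat, $\max u^W_{V'}=o(\ell^2)$ in probability, whatever the shifted phases are. Thus, with probability tending to one, the function $v_{\mathcal S}=W+u_{V'}^W$, which is stable on $V'$, satisfies
\begin{equation}\label{e:base}
(1+\delta/3)\ell^2\le v_{\mathcal S}\le(1+5\delta/6)\ell^2\quad\text{on }\bar V.
\end{equation}
The number of sets $\mathcal S$ is bounded, so this holds for all of them simultaneously.

\emph{Pasting.} Take for $\mathcal S$ the set of successful candidates. Let $v=\min(v_B,v_{\mathcal S})$ on each $B\in\mathcal S$, and $v=v_{\mathcal S}$ elsewhere. By \eqref{e:dip} and \eqref{e:base}, we have $v_{\mathcal S}<v_B$ on $\partial B$, and $v_B<v_{\mathcal S}$ on the core. So \eqref{e:mono} shows that $v$ is stable on all of $V$, whence $u_V\le2\ell^2$.

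With $\beta=2/M$ and $k$ large, we have proved that
\[
\liminf_Lf_L(\zeta',\beta)\le CM^d\exp\{-ck^d\}<\beta.
\]
By Theorem~\ref{t:crit}, the density $\zeta'-C_1\beta^{1/(4d+2)}\ge\zf+c_2k^{-d-2}-Ck^{-d-3}$ is flat. For large $k$ it exceeds $\zf$, a contradiction.
\end{proof}

We now use this to make a droplet grow. Let $\Phi:\mathbb R\to\mathbb R$ be smooth and convex, with $\Phi(0)=0$, $1\le\Phi'\le2$ and $\Phi''(0)$ large. For $x\in\mathbb R^d$ put
\[
\psi_{x,r}(y)=r^2\,\Phi\Big(\frac\delta4\Big(1-\frac{|y-x|_2^2}{r^2}\Big)\Big).
\]
Writing $\varrho=|y-x|_2/r$, we have $\Delta\psi_{x,r}=-\frac\delta4\Phi'+\frac{\delta^2\varrho^2}{8d}\Phi''+O(1/r)$ for $\varrho\le2$. So there is $\theta\in(0,1/4)$ such that, for large $r$,
\begin{equation}\label{e:barrier}
\Delta\psi_{x,r}\ge-\delta\ \text{ if }\varrho\le2,\qquad\Delta\psi_{x,r}\ge K+1\ \text{ if }|\varrho-1|\le3\theta.
\end{equation}

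\begin{lemma}\label{l:grow}
Let the density be $\zf+3\delta$, let $\phi\equiv0$, and let $O=\{y\in\Z^d:|y-x|_2\le2r\}$. There is $\epsilon>0$ such that the following event $E(x,r)$ has probability tending to one as $r\to\infty$, uniformly in $x$. Every $v\ge0$ which is stable on $O$ and satisfies $v\ge\psi_{x,r}$ on $O$ also satisfies $v\ge\psi_{x,r}+\epsilon r^2$ on $O$.
\end{lemma}

\begin{proof}
Write $\psi=\psi_{x,r}$. Where $\varrho>1+\theta$ we have $\psi\le-cr^2$, and there is nothing to prove. Let $\ell=\lfloor\theta r/(2\sqrt d)\rfloor$. Cover the region $\varrho\le1+\theta$ by a bounded number of cores $z+B_{a\ell}$ centered in it, and put $B=z+B_\ell$.

If $|z-x|_2\ge(1-2\theta)r$, then $\Delta\psi\ge K+1$ on $B$. Apply \eqref{e:down} with $W=\lfloor\max(\psi,0)\rfloor\1_{\partial B}$. By Lemma~\ref{l:pot}(a), w.o.p.\ every $v$ as above satisfies, on the core,
\[
v\ge\psi+G_B(\Delta\psi-K)-1-\ell^{7/4}\ge\psi+c\ell^2.
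\]

Otherwise $\psi\ge cr^2$ on $\bar B$. Apply Lemma~\ref{l:move} with $w=\psi-\ell^{7/4}$. W.o.p.\ we have $\psi-2\ell^{7/4}\le W\le\psi$ on $\bar B$, so that $v\ge W+u_B^W$ by \eqref{e:down}. The shifted configuration is Poisson with intensity at least $\zf+2\delta$, and the shifted phases are asymptotically uniform and independent of it. By Lemma~\ref{l:rise}, $v\ge\psi+c\ell^2$ on the core, with probability tending to one.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:flat} for the SSM]
At density $\zf+4\delta$ the odometer $u$ is finite. Write the configuration as $\xi_1+\xi_2$, with independent Poisson fields of densities $\zf+3\delta$ and $\delta$. Then $u$ is also stable for $\xi_1$.

Put $r_k=(1+\epsilon')^kr_0$, $x_k=3r_ke_1$ and $\psi_k=\psi_{x_k,r_k}$. Choose $\epsilon'>0$ so small that $\psi_{k+1}\le\max(\psi_k+\epsilon r_k^2,0)$. Let $E_k$ be the event $E(x_k,r_k)$ for $\xi_1$. On $E_k$, the inequality $u\ge\psi_k$ implies $u\ge\psi_{k+1}$. Let $S$ be the event that $\xi_2\ge K+\psi_0$ on $\{\psi_0>0\}$. It has positive probability, is independent of the $E_k$, and implies $u\ge\psi_0$.

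The event $E_k$ depends only on the slab $r_k-1\le y_1\le5r_k+1$. So it is independent of the family of all but $D$ of the other events, where $D$ depends only on $\epsilon'$. By the Lov\'asz local lemma \cite{AS}, if every $\PP[E_k^c]$ is at most $q(1-q)^D$, then $\PP[E_0\cap\dots\cap E_{n-1}]\ge(1-q)^n$. Take $1-q=(1+\epsilon')^{-1/2}$ and $r_0$ large. Let $N$ be the first $k\ge0$ for which $S\cap E_k$ fails. Then $\PP[N\ge n]\ge cr_n^{-1/2}$, so that
\begin{equation}\label{e:inf}
\EE\,r_N=\infty.
\end{equation}
If $N\ge k\ge1$, then $u\ge\psi_k$. Hence $u\ge\delta r_k^2/8$ on a fraction at least $1/7$ of the sites $je_1$, $1\le j\le\lceil6r_k\rceil$.

Choose $M$ with $\PP[u(0)\ge M]<1/7$. By the ergodic theorem, the sites with $u\ge M$ have density less than $1/7$ along the positive axis. In particular $N<\infty$ a.s. The event $\{N=k\}$ depends only on the slab $0<y_1\le\lceil6r_k\rceil$. So we can repeat the experiment after translating by $\lceil6r_N\rceil e_1$, and so on. This cuts the positive axis into intervals of i.i.d.\ lengths. By \eqref{e:inf}, the intervals with $N=0$ or $\delta r_N^2/8<M$ make up a vanishing fraction of the total length. In each of the other intervals, $u\ge M$ on a fraction at least $1/7$ of the sites. This is a contradiction.
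\end{proof}

\section{The time of absorption}\label{s:time}

In this section we consider the ARW and fix $\zeta<\zeta_1<\zeta_2<\zeta_c$. We first note that a sparse set of distant particles does little harm.

\begin{lemma}\label{l:sparse}
Let $\xi$ be a Poisson field with intensity at most $\zeta_1$. Let $\chi$ be a deterministic configuration with at most $r^{4d}$ particles, at most $r^{d-1/4}$ of them in any translate of $B_r$, and none within distance $r/3$ of $x$. Then, for any site $z$ and any finite set, the odometer of $\xi+\chi+\delta_z$ in that set is at most $\sqrt r/2$ at $x$, w.o.p.\ at scale $r$.
\end{lemma}

\begin{proof}
Replace each particle of $\chi$ by a Poisson$(r^{1/16})$ number of particles, which w.o.p.\ removes none. Force each of these to make $t=\lfloor r^{2-1/(4d)}\rfloor$ steps. W.o.p.\ none of them visits $x$. Their final positions form a Poisson field with intensity at most
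\[
Cr^{1/16}r^{d-1/4}t^{-d/2}\le Cr^{-1/16}\le(\zeta_2-\zeta_1)/2.
\]
A further Poisson field of density $(\zeta_2-\zeta_1)/2$ has a particle at $z$ with a fixed positive probability. Now apply \eqref{e:up}, and Theorem~\ref{t:main} at density $\zeta_2$.
\end{proof}

Fix a large $n$ and put $m=\lfloor\sqrt n\rfloor$. A \emph{system} is a triple $(\Omega,\mu,\chi)$. Here $\Omega\subset B_n$, $\mu\le\zeta_1$ is a Poisson intensity on $\Omega$, and $\chi$ is a deterministic configuration on $\Omega$ with at most $m^{d-1/4}$ particles in any translate of $B_m$. The system is \emph{$R$-clean} if $B_R\subset\Omega$, and $\mu=\zeta$ and $\chi=0$ on $B_R$. Let $F=\min(u_\Omega(0),n)$ for the configuration $\xi+\chi$, where $\xi$ is Poisson with intensity $\mu$.

The \emph{influence} $I(y)\ge0$ is the increase of $\EE F$ caused by one more particle at $y$. It vanishes off $\Omega$. Forcing this particle to jump once and using \eqref{e:up}, we see that
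\begin{equation}\label{e:sub}
\Delta I\ge0\quad\text{on }\Omega\setminus\{0\}.
\end{equation}
Let $\Gamma(R)\le n$ be the supremum of $I(y)$ over all $R$-clean systems and all $y\notin B_R$.

\begin{lemma}\label{l:contract}
For $7m\le R\le n$ we have $\Gamma(R)\le(1-c)\Gamma(R-6m)+C\exp\{-n^c\}$.
\end{lemma}

\begin{proof}
Write $\Gamma'=\Gamma(R-6m)$ and fix an $R$-clean system. By \eqref{e:sub} and the maximum principle, it suffices to bound $I(z)$ for $|z|=R-4m$. We will empty a box around $z$, show that this makes the influence of $z$ small, and then control the effect of the emptying.

Let $r_0$ be a large constant, $r_j=2^jr_0$ and $Q_j=z+B_{r_j}$. Move each particle of $Q_0$ for $t_0$ steps, and then until it is outside $Q_0$. If $t_0$ is a large constant, the intensity of the final positions is at most $\zeta_1-\zeta$. Let $w$ be the expected odometer of these moves. It is bounded by a constant and supported in a cube $Q=z+B_C$. For $s\in[0,1]$, the intensity $\mu_s=\mu+s\Delta w$ results from moving each particle with probability $s$. The system $(\Omega,\mu_s,\chi)$ is $(R-6m)$-clean, and $\mu_1=0$ on $Q_0$. Denote its influence by $I_s$.

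\emph{Step 1.} We show that
\begin{equation}\label{e:half}
I_1(z)\le\Gamma'/2+C\exp\{-n^c\}.
\end{equation}
Work with the intensity $\mu_1$. Let $u^+$ and $F^+$ refer to the system with the extra particle at $z$. Say that level $j$ is \emph{calm} if $u^+\le\sqrt{r_j}$ on $\partial Q_j\cup\partial_iQ_j$. By Lemma~\ref{l:sparse}, the level with $m/2<r_j\le m$ is calm w.o.p.\ at scale $n$. On that event, let $j$ be the first calm level.

We use \eqref{e:restr} on both sides of $\partial Q_j$. On the outside, $F^+-F\le Y_j$, where $Y_j\ge0$ is the increase of $F$ in the domain $\Omega\setminus Q_j$ caused by adding $\lfloor\sqrt{r_j}\rfloor$ particles at every site of $\partial Q_j$. These particles are more than $2m$ away from those of $\chi$, and there are at most $Cr_j^{d-1/2}$ of them. So when we add them one at a time, all the intermediate triples are $(R-6m)$-clean systems. Therefore $\EE Y_j\le Cr_j^d\Gamma'$.

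On the inside, $u^+\le v_j$. Here $v_j$ is the odometer in $Q_j$ with the extra particle at $z$, and with $d\lfloor\sqrt{r_j}\rfloor$ more particles at every site of $\partial_iQ_j$. If $j\ge1$, then level $j-1$ is not calm, so the event
\[
\mathcal E_j=\{v_j>\sqrt{r_{j-1}}\text{ somewhere on }\partial Q_{j-1}\cup\partial_iQ_{j-1}\}
\]
occurs. If $j=0$ and $F^+\neq F$, then the event
\[
\mathcal E_0=\{v_0>0\text{ somewhere on }\{|x-z|=\lfloor r_0/2\rfloor\}\}
\]
occurs. Indeed, otherwise no particle crosses this sphere, and by \eqref{e:restr} the particle at $z$ has no effect outside it. Each $\mathcal E_j$ depends only on $Q_j$, so it is independent of $Y_j$. We claim that $\PP[\mathcal E_j]\le C\exp\{-r_j^c\}$. Given this, $\sum_j\PP[\mathcal E_j]\,\EE Y_j\le\Gamma'/2$ for $r_0$ large, and \eqref{e:half} follows.

For $j\ge1$ the claim follows from Lemma~\ref{l:sparse}. For $j=0$, the cube $Q_0$ contains only $Cr_0^{d-1/2}$ particles, located at $z$ or on $\partial_iQ_0$. We use the single-site form of \eqref{e:replace}. Stabilize with constant capacity one at a site $x$, and then look at its current true capacity. With probability $p$ this is one and we are done. Otherwise we continue with capacity zero at $x$. Doing so for each site, we dominate $v_0$ by the system with i.i.d.\ Bernoulli$(p)$ traps. Take cells of side $n_0=\lceil r_0^{1-1/(4d)}\rceil$. There are far fewer particles than $n_0^d$. So w.o.p.\ every cell meeting $z+B_{2r_0}$ keeps at least $pn_0^d/2$ vacant traps at all times. By Lemma~\ref{l:cross} below, w.o.p.\ no particle travels a distance $r_0/4$. This proves the claim.

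\emph{Step 2.} Let $k(s)$ be the increase of $\EE F$ when $\mu$ is replaced by $\mu_s$. By \eqref{e:up}, forced moves away from the origin can only increase $\EE F$, also when the extra particle at $z$ is present. Hence
\begin{equation}\label{e:persist}
k(s)\ge0\qquad\text{and}\qquad I_s(z)\ge I_0(z)-k(s).
\end{equation}
The derivative of $\EE F$ with respect to the Poisson intensity at $y$ is the influence of $y$. Also $w\le CG_Q(z,\cdot)$. Using \eqref{e:sub} and \eqref{e:persist},
\begin{align*}
k'(s)&=\sum_yI_s(y)\Delta w(y)=\sum_yw(y)\Delta I_s(y)\le C\,G_Q(\Delta I_s)(z)\\
&=C\big(E_zI_s(X_{T_Q})-I_s(z)\big)\le C\big(\Gamma'-I_0(z)+k(s)\big).
\end{align*}
Since $I_0(z)\le\Gamma'$, Gr\"onwall's inequality gives $k(1)\le C(\Gamma'-I_0(z))$. With \eqref{e:half} and \eqref{e:persist},
\[
I_0(z)\le\Gamma'/2+C\exp\{-n^c\}+C(\Gamma'-I_0(z)).
\]
Rearranging proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:time}]
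Iterating Lemma~\ref{l:contract} about $\sqrt n/6$ times gives $\Gamma(n-1)\le C\exp\{-n^c\}$. By Theorem~\ref{t:main}, w.o.p.\ $u(0)<n$ and $u\le\sqrt m$ on $\partial B_n$. In that case, by \eqref{e:restr}, $u(0)$ is at most the odometer in $B_n$ with $d\lfloor\sqrt m\rfloor$ extra particles at every site of $\partial_iB_n$. Adding these one at a time, we get
\[
\PP[u(0)\ne u_{B_n}(0)]\le Cn^d\,\Gamma(n-1)+C\exp\{-n^c\},
\]
which is the first statement.

For the second, start only the particles of $B_M$, where $M\ge n$. Run the continuous time process using stacks of jump and sleep instructions, and let $v_t\le u$ count the jumps made up to time $t$. Suppose that $v_t\ge u_{B_n}$ fails. Then $\min(v_t,u_{B_n})$ is unstable at some $x\in B_n$. By \eqref{e:mono}, $v_t(x)<u_{B_n}(x)$ and $v_t$ is unstable at $x$, so $x$ holds an active particle. Hence, at rate at least one, the process reads one of the instructions used in the stabilization of $B_n$. By Theorem~\ref{t:main}, w.o.p.\ there are at most $n^{d+2}$ of those. So w.o.p.\ $v_t\ge u_{B_n}$ at time $t=2n^{d+2}$.

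By the first statement and translation invariance, w.o.p.\ $u_{B_n}=u$ on $B_1$. Then no jump to or from the origin occurs after time $2n^{d+2}$. At most one further change happens there, when a particle falls asleep, and it comes after an exponential time. Thus $\tau\le3n^{d+2}$ w.o.p., uniformly in $M$. The infinite system is the limit of these finite ones on bounded space-time windows \cite{RS,R}, so the same bound holds for it.
\end{proof}

\begin{remark}\label{r:ssm}
For the SSM a forced jump changes a phase, and the proof of \eqref{e:sub} breaks down. We leave open whether Theorem~\ref{t:time} holds for that model.
\end{remark}

\section{Proof of the Trapping Lemma~\ref{l:trap}}\label{s:trap}

We realize $\hat u_V$ by releasing the particles one at a time, each walking until it finds a vacant trap. A \emph{cell} is a cube in a fixed tiling of $\Z^d$ with side $n\ge2$.

\begin{lemma}\label{l:cross}
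Suppose that every cell meeting $x+B_{Jn}$ has at least $\delta n^d/2$ vacant traps. Then a particle started at $x$ is absorbed before leaving $x+B_{Jn}$, except with probability $q\le Ce^{-c\delta J}$. The constants depend only on $d$.
\end{lemma}

\begin{proof}
The walk is at any given site of its starting cell, at one of the times $n^2$ and $n^2+1$, with probability at least $cn^{-d}$. So each stretch of $n^2+1$ steps that starts in $x+B_{Jn}$ meets a vacant trap with probability at least $c\delta$. The walk leaves $x+B_{Jn}$ during the first $J$ stretches with probability at most $Ce^{-cJ}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:trap}]
By translating the tiling we may take $x=0$. By monotonicity we may keep only the sources in $V$, keep all traps of $\Z^d$, and remove the killing. Write $\hat u$ for the resulting odometer, and put $\epsilon=c_1\delta^{2d+1}$. We choose, in this order, $J=\lceil C(d)\delta^{-2}\rceil$, a small $\alpha>0$ depending on the law of a block, and a large $n$, such that cells are unions of blocks. Fix $r\ge1$, and let $A_0$ be the union of the cells meeting $B_r$. Distances between cells are counted in cells, in the supremum norm.

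\emph{The cluster.} A cell is \emph{exhausted} when it has fewer than $\delta n^d/2$ vacant traps. Let $\mathcal A$ be the smallest union of cells which contains $A_0$, and contains every finally exhausted cell within distance $3J$ of $\mathcal A$. For large $n$ a cell is initially exhausted with small probability, and only finitely many other cells ever become exhausted. So $\mathcal A$ is a.s.\ finite. It has at most $e^{C(J)j}$ possible values with $j$ cells.

Fix a possible value $A$, and let $U$ and $U'$ be the unions of the cells within distance $J$ and $3J$ of $A$. Then $|U|\le|U'|\le(7J)^d|A|$. Choose $M\ge\max_{|y|\ge r}G_U(0,y)$ and put
\begin{equation}\label{e:h}
h=1+\frac\alpha MG_U(0,\cdot),\qquad e^{-\theta}=1-\frac1{G_U(0,0)+M/\alpha}.
\end{equation}
Then $h$ is harmonic on $U\setminus\{0\}$, $e^\theta Ph(0)=h(0)$, $h\ge1$, and $h(y)\le e^\alpha$ for $|y|\ge r$.

\emph{A supermartingale.} Condition on $s^\pm$, and stop the process if a cell of $U'\setminus A$ is exhausted. This never happens on $\{\mathcal A=A\}$. We distinguish two kinds of pieces in the trajectories.
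\begin{itemize}
\item A \emph{run} starts when a particle is released in $U$, or when a crossing ends in $A$. It ends when the particle is absorbed or leaves $U$.
\item A \emph{crossing} starts when a particle, not already in a crossing, is on $\partial U$. It \emph{fails} if the particle reaches $A$ or leaves $U'$, and it succeeds if the particle is absorbed first.
\end{itemize}
These pieces are disjoint in time, and all jumps from the origin occur in runs. Give a run that starts at $y$ and makes $j$ jumps from the origin the weight $e^{\theta j}/h(y)$. By optional stopping, its conditional mean is at most one. Give a failed crossing the weight $e^{2\alpha}$, and a successful one the weight $e^{-Cq\alpha}$. By Lemma~\ref{l:cross} the conditional mean is again at most one, for a numerical constant $C$.

A run that follows a crossing starts at a site with $|y|\ge r$, and there are at most $|U'|$ successful crossings. So if $N$ is the number of failed crossings,
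\begin{equation}\label{e:super}
\EE\Big[\exp\Big\{\theta\hat u(0)+\alpha N-Cq\alpha|U'|-\sum_{y\in U}s^+(y)\log h(y)\Big\};\ \mathcal A=A\ \Big|\ s^\pm\Big]\le1.
\end{equation}
On $\{\mathcal A=A\}$, every cell of $A\setminus A_0$ ends up exhausted. A particle absorbed in $A$ either was released in $U$ or has made a failed crossing. Therefore
\[
N\ge s^-(A\setminus A_0)-\delta|A|/2-s^+(U).
\]
Insert this in \eqref{e:super} and use the independence of the blocks:
\begin{multline*}
\EE\big[e^{\theta\hat u(0)};\mathcal A=A\big]\le e^{\alpha\delta|A|/2+Cq\alpha|U'|}\\
\times\EE\, e^{2\alpha s^+(U\setminus A_0)-\alpha s^-(A\setminus A_0)}\times\EE\prod_{y\in A_0}\big(e^\alpha h(y)\big)^{s^+(y)}.
\end{multline*}
For small $\alpha$, a first order expansion in each block bounds the first expectation by $\exp\{3\alpha\epsilon|U|-\alpha\delta|A\setminus A_0|\}$. Since $s^+\le\xi+C$, the second is at most $\exp\{Ch(A_0)\}$. We choose $J$, and then $c_1$, so that $(Cq+3\epsilon)(7J)^d\le\delta/4$. This gives
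\[
\PP[\hat u(0)\ge l,\ \mathcal A=A]\le\exp\{-\theta l-\alpha\delta|A|/4+Ch(A_0)\}.
\]
For large $n$ we have $\sum_Ae^{-\alpha\delta|A|/8}\le1$. Hence
\begin{equation}\label{e:final}
\log\PP[\hat u(0)\ge l]\le\sup_A\big\{-\theta l-c|U|+Ch(A_0)\big\},
\end{equation}
where $\theta$ and $h$ depend on $A$ through \eqref{e:h}.

\emph{Choice of the parameters.} For $d=1$ take $r=1$ and $M=C|U|$. Then $h\le2$ and $\theta\ge c/|U|$, so \eqref{e:final} is at most $C-c\sqrt l$.

For $d\ge3$ take $r$ as in \eqref{e:r} and $M=Cr^{2-d}$. Then $h(A_0)\le Cr^d$ and $\theta\ge\gamma_d-Cr^{2-d}$. So \eqref{e:final} is at most $-\gamma_dl+Cr^d$.

For $d=2$ take $r$ as in \eqref{e:r}. Since $P^t(y,y')\le C/t$, the walk leaves $U$ within $C|U|$ steps with probability at least $1/2$, from any starting point. So the killed transition probabilities are at most $Ct^{-1}e^{-ct/|U|}$, and $G_U(0,y)\le C+\sum_{t\le|U|}P^t(0,y)$. It follows that
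\[
G_U(0,0)\le\tfrac1\pi\log|U|+C,\qquad G_U(0,y)\le C+C\log_+\big(|U|/|y|^2\big)\quad(y\ne0).
\]
Put $\Lambda=1+\log(|U|/r^2)\geq1$ and $M=C\Lambda$. Then $h(y)\le C+C\log_+(r/(1+|y|))$, so $h(A_0)\le Cr^2$. Moreover
\[
\theta\ge\frac\pi{\log r^2+C\Lambda}\ge\frac\pi{\log r^2}-\frac{C\Lambda}{\log^2r}.
\]
As $l\le Cr^2\log^2r$, the right side of \eqref{e:final} is at most
\[
-\frac{\pi l}{\log r^2}+\sup_U\big\{Cr^2\Lambda-c|U|\big\}\le-\frac{\pi l}{\log r^2}+Cr^2.
\]
This is the bound in \eqref{e:main}.
\end{proof}

\section{Potentials and transport of particles}\label{s:aux}

\begin{proof}[Proof of Lemma~\ref{l:pot}]
Let $h>0$ equal one outside a finite set. A jump from $y$ multiplies the product of $h$ over all particles by a factor with conditional mean $Ph(y)/h(y)$. So, by Fatou's lemma,
\begin{equation}\label{e:mart}
\EE\exp\Big\{\sum_y\D v(y)\log h(y)+\sum_yv(y)\log\frac{h(y)}{Ph(y)}\Big\}\le1.
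\end{equation}

(a) Let $g=G_B(x,\cdot)$, so that $g\le CL$ and $g(B)\le CL^2$. On $B$ we have $\Delta g=-\delta_x$, and on $\partial B$ the function $Pg$ is the law of $X_{T_B}$ under $P_x$. Take $h=1+\theta g$ with $\theta=\pm L^{-3/2}$. The exponent in \eqref{e:mart} equals
\[
\theta\big[v(x)-E_xW(X_{T_B})-G_B(\xi-\sigma)(x)\big]+O(L^{-2})\big(v(x)+G_B\xi(x)+L^2\big).
\]
By Markov's inequality, w.o.p.\ it is at most $L^{1/5}$ for both signs of $\theta$. Since $\sum g^2\le CL^3$, a Chernoff bound gives $|G_B(\xi-\zeta)(x)|\le L^{17/10}$ w.o.p. These bounds imply first that $v(x)\le CL^2$, and then (a).

(b) By (a), it suffices to know that $\sum_y|G_B(x,y)-G_B(x',y)|\le CL$ for neighbors $x,x'$. Couple two continuous time walks so that they share all coordinates but one, in which they move independently until they meet. Their distance is a martingale started at one. So they spend an expected time at most $CL$ apart and both in $B$. If one of them leaves $B$ first, the other is at a distance from $\partial B$ whose mean is at most one, and it stays in $B$ for a further expected time at most $CL$.

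(c) Let $x$ lie on a face of $B$, let $m=\lceil\beta L\rceil$, and let $Q$ consist of the $m$ layers of $B$ closest to that face. Put $g=G_Q(x,\cdot)$. Then $g\le2d$. By gambler's ruin, $g(Q)\le Cm$ and $P_x[X_{T_Q}\in B]\le1/m$. For $h=1+g$, the exponent in \eqref{e:mart} is at least
\[
\frac{v(x)}{2d+1}-G_Q\xi(x)-\frac{\max v}m.
\]
Except with probability $2e^{-m}$, this exponent is at most $m$ and $G_Q\xi(x)\le Cm$. This gives (c).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:move}]
Extend $w$ by zero. Let $\mu$ equal $\zeta$ on $B$, $\max(-\Delta w,0)$ on $\partial B$, and zero elsewhere. Extend $\nu$ as $\nu=\mu+\Delta w\ge0$. Our walkers are the particles of $\xi$ in $B$, together with auxiliary Poisson particles of intensity $\mu$ on $\partial B$. A walker at $x\in\bar B$ jumps with probability $\alpha(x)=w(x)/(w(x)+\nu(x))\ge c$, and otherwise stops. Outside $\bar B$ it always stops. Let $W$ be the total odometer of the walkers.

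(a) The expected number of visits to each site is the unique solution $N$ of $N=\mu+P(\alpha N)$, and $N=w+\nu$ is a solution. So $\EE W=w$, and the final positions form a Poisson field with intensity $\nu$. On $B$ this field is $\xi+\D W$.

(b) The variable $W(x)$ is compound Poisson. Each nonzero summand is geometric, with mean at most $G_{\bar B}(x,x)\le CL$. So $\log\EE e^{\theta(W(x)-w(x))}\le C\theta^2L^3$ for $|\theta|\le c/L$. Take $\theta=\pm L^{-3/2}$ and apply Markov's inequality.

(c) Fix $x\in B$ and $y=x+e_1$. In every path, erase all the excursions $x,y,x$. The probability of a path is a product over its steps. So, given the reduced paths, each remaining visit to $x$ carries an independent geometric number of erased excursions, with ratio $\alpha(x)\alpha(y)/(2d)^2\in[c,1/4]$. The number of walkers that jump from $x$ is Poisson with mean at least $w(x)/(CL)\ge cL$. Hence, except with probability $Ce^{-cL}$, there are at least $cL$ such visits. In that case the total number of erased excursions, taken modulo $\kappa$, is within $Ce^{-cL}$ of uniform.

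Each excursion adds $\delta_x+\delta_y$ to $W$ and does not affect the endpoints of the paths. So adding $\delta_x+\delta_y$ to $W$ changes the law of $(\xi,\xi+\D W,W\bmod\kappa)|_B$ by at most $Ce^{-cL}$ in total variation. The restrictions to $B$ of the vectors $\delta_x+\delta_{x+e_1}$, $x\in B$, form a triangular system. Thus every element of $(\Z/\kappa\Z)^B$ is a sum of at most $\kappa|B|$ of them, and adding it changes the law by at most $C|B|e^{-cL}$. Averaging over all elements proves (c).
\end{proof}

\end{document}
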